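\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathcal T}
\newcommand{\Q}{\mathcal Q}
\newcommand{\cd}{\mathsf{CD}}
\newcommand{\di}{\mathsf d}
\newcommand{\m}{\mathfrak m}
\newcommand{\g}{\mathsf g}
\newcommand{\va}{\mathbf a}
\newcommand{\vp}{\mathbf p}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
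\numberwithin{equation}{section}

\title{\textbf{Validity of the curvature-dimension condition\\ in Teichm\"uller spaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a smooth Finsler manifold, the curvature-dimension condition $\cd(K,N)$ is equivalent to a lower bound on the weighted Ricci curvature. The Teichm\"uller metric falls outside this theory, because its dual norm is not twice differentiable, and singularities of this kind are known to destroy synthetic curvature bounds in other settings. We prove that the Teichm\"uller space of closed surfaces of genus $g\geq2$, with the Teichm\"uller distance and the K\"ahler--Einstein volume, is nevertheless a $\cd(K,N)$ space for every $N>6g-6$ and some $K=K(g,N)<0$. We also show that, along the principal stratum, the flag curvature of the Teichm\"uller metric lies between $-4$ and $8$, the lower bound being attained. As in the work of Magnabosco and Rossi \cite{MR} on norms of low regularity, we compute the Jacobian of the geodesic flow in coordinates adapted to the norm, and we isolate the factor that records its singularities.
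\end{abstract}

\tableofcontents

\section{Introduction}

This paper is concerned with the Ricci curvature of the Teichm\"uller metric. We show that it is bounded from below, both in the classical sense, in the directions where the metric is smooth, and globally, in the synthetic sense of Lott--Sturm--Villani.

\subsection{Curvature-dimension conditions and singular norms}

The $\cd(K,N)$ condition \cite{Sturm,LV} expresses a lower Ricci bound $K$ and an upper dimension bound $N$ as a convexity property of entropies along optimal transport. Ohta \cite{Ohta09} proved that, for a smooth and strongly convex Finsler metric, it is equivalent to a bound on the weighted Ricci curvature. He then verified it for the Hilbert and Funk geometries \cite{Ohta13}.

When the norm is less regular, there is no such criterion. Magnabosco and Rossi \cite{MR} studied this situation in the sub-Finsler Heisenberg group. Using convex trigonometric functions as coordinates, they computed the Jacobian of the exponential map at the covectors where the dual norm is twice differentiable, and deduced the failure of $\cd(K,N)$. They also showed that singular directions cannot be discarded, since they may carry a positive amount of mass, and that a corner of the unit ball rules out even the weaker measure contraction property. The same happens whenever the norm is not strongly convex \cite{BMRT}. The failure of $\cd(K,N)$ has recently been extended to all non-abelian sub-Finsler Carnot groups \cite{SF}.

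\subsection{The curvature of the Teichm\"uller metric}

Let $\T$ be the Teichm\"uller space of closed surfaces of genus $g\geq 2$, and let $\di$ be the Teichm\"uller distance. It comes from a Finsler metric, whose dual is the $L^1$-norm on holomorphic quadratic differentials. This dual norm fails to be $C^{1,1}$ at the differentials with a multiple zero \cite{Royden}, so the Teichm\"uller norm is neither smooth nor strongly convex. The distance is $C^2$ off the diagonal, but not $C^{2+\varepsilon}$ \cite{Rees02,Rees04}.

The holomorphic curvature of this metric is $-4$ \cite{Royden}. Most other results on its curvature exclude upper bounds: it is not Busemann non-positively curved \cite{Masur}, it is not Gromov hyperbolic \cite{MW}, and it has non-convex balls \cite{FR}. In the thin part it resembles a product with the maximum metric \cite{Minsky}. As for lower bounds, $\di$ is bi-Lipschitz to the K\"ahler--Einstein distance \cite{LSY}, but the $\cd(K,N)$ condition is not a bi-Lipschitz invariant. Ohta lists the Teichm\"uller metric among the basic Finsler structures whose Ricci curvature is not understood, see \cite{Ohta14}. To our knowledge, no lower bound on its Ricci curvature, classical or synthetic, has been established.

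\subsection{Main results}

Let $\m$ be the volume of the K\"ahler--Einstein metric of $\T$. It is smooth and invariant under the mapping class group. Our main result is the following, cf.\ Section \ref{sec:proof}.

\begin{theorem}\label{thm:main}
For every $g\geq2$ and every $N>6g-6$ there exists $K<0$ such that $(\T,\di,\m)$ satisfies the $\cd(K,N)$ condition.
\end{theorem}

In particular, Teichm\"uller geodesics satisfy the Brunn--Minkowski inequality $\mathsf{BM}(K,N)$, uniformly up to the boundary of moduli space. Since $\dim_\R\T=6g-6$, the range of $N$ is optimal, except possibly for its endpoint. The constant $K$ comes from a compactness argument and is not explicit.

Our second result concerns the directions dual to \emph{principal} differentials, that is, those with simple zeros. There the metric is smooth and strongly convex, and we obtain explicit bounds that do not depend on the genus, cf.\ Section \ref{sec:flag}.

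\begin{theorem}\label{thm:flag}
Let $v$ be a unit vector dual to a principal quadratic differential. Then every flag with pole $v$ has curvature in $[-4,8]$, and the value $-4$ is attained. In particular, $\mathrm{Ric}(v)\geq-4(6g-7)$.
\end{theorem}

Theorem \ref{thm:flag} does not imply Theorem \ref{thm:main}, as it takes into account neither the measure nor the singular directions. To deal with them we use period coordinates, whose role resembles that of convex trigonometry in \cite[Sec.\ 5]{MR}. The Jacobian of the geodesic flow turns out to be a product
\[
W(\g_sq)\,e^{-2ks}\,\big|\det\big(\mathbf P-S(s)\mathbf A\big)\big|,
\]
cf.\ Proposition \ref{prop:jac}. For principal $q$, the factor $W$ is a determinant of second derivatives of the dual norm. It corresponds to the derivative of the duality map in \cite{MR}, and it blows up when two zeros collide. The main point is that $\log W$, although unbounded, has bounded first and second derivatives along all geodesics, cf.\ Theorem \ref{thm:W}. Hence, in contrast with \cite{MR}, the Jacobian computation leads here to a positive result. We also show that mass can be transported only along differentials whose zeros have order at most two, and that the same estimate holds for them.

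Several ingredients come from elsewhere. The derivative of the projection in period coordinates goes back to Douady and Hubbard \cite{DH}; see \cite{Dumas,KW} for its relation with the Hodge norm. The monotonicity of the matrix $S(s)$ is a form of Forni's estimate \cite{Forni}. We control its higher derivatives with the resolvent argument used for effective conductivities of composites \cite{GP}. The expression of curvature as a matrix Schwarzian is classical, see \cite{AD}. The estimate of $W$ rests on the moduli space of multi-scale differentials \cite{BCGGM,CMZ}, and it compares the same two line bundles as \cite{KZ}. The passage from Jacobians to entropies follows \cite{CMS,Ohta09}.

\subsection*{Structure of the paper}

Section \ref{sec:prelim} collects the background. In Section \ref{sec:linear} we compute the linearized geodesic flow and prove Theorem \ref{thm:flag}. Section \ref{sec:W} contains the estimate of $W$. In Section \ref{sec:CD} we study optimal transport and prove Theorem \ref{thm:main}.

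\section{Preliminaries}\label{sec:prelim}

Throughout the paper, $d:=3g-3$ and $n:=2d$.

\subsection{The $\cd(K,N)$ condition}

For $K<0$, $N>1$, $t\in[0,1]$ and $\theta>0$, set
\[
\sigma^{(t)}_{K,N}(\theta):=\frac{\sinh(t\theta\sqrt{-K/N})}{\sinh(\theta\sqrt{-K/N})},\qquad
\tau^{(t)}_{K,N}(\theta):=t^{1/N}\,\sigma^{(t)}_{K,N-1}(\theta)^{1-1/N}.
\]
Both coefficients are equal to $t$ for $\theta=0$.

\begin{definition}
A metric measure space satisfies $\cd(K,N)$ if the following holds for all probability measures $\mu_0=\rho_0\m$ and $\mu_1=\rho_1\m$ with finite second moment. There are an optimal plan $\pi$ and an associated Wasserstein geodesic $\mu_t=\rho_t\m$ such that, for all $N'\geq N$ and $t\in[0,1]$,
\begin{equation}\label{eq:CD}
\int\rho_t^{1-\frac1{N'}}d\m\geq\int\Big[\tau^{(1-t)}_{K,N'}(\di(x,y))\,\rho_0(x)^{-\frac1{N'}}+\tau^{(t)}_{K,N'}(\di(x,y))\,\rho_1(y)^{-\frac1{N'}}\Big]d\pi(x,y).
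\end{equation}
\end{definition}

\begin{remark}\label{rmk:coeff}
If $\kappa>0$ and $N\geq2$, then $\sigma^{(t)}_{-\kappa,N}\geq\tau^{(t)}_{-2\kappa,N}$. Indeed, for $t\in(0,1)$ the function $f(a):=\log(t\sinh a/\sinh ta)$ is convex and increasing on $[0,\infty)$, with $f(0)=0$. The claim reads $f(a)\leq\frac{N-1}{N}f(\Lambda a)$ with $\Lambda:=\sqrt{2N/(N-1)}$, and it holds because $\Lambda\geq\frac N{N-1}$.
\end{remark}

\subsection{The Teichm\"uller metric}

The space $\T$ is a complex manifold of dimension $d$. Its cotangent space at $X$ is the space $Q(X)$ of holomorphic quadratic differentials, with the norm $\norm\psi:=\int_X|\psi|$. The pairing with a Beltrami differential $\mu$ is $\langle\psi,\mu\rangle:=\int_X\psi\mu$, and its real part identifies the bundle $p\colon\Q\to\T$ of quadratic differentials with the real cotangent bundle.

The Teichm\"uller flow $\g_s$ applies the matrix $\diag(e^s,e^{-s})$ to the natural coordinates of a non-zero differential. It is continuous, and it preserves the norm and the orders of the zeros. We set
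\[
\Phi_t(q):=\g_{t\norm q}\,q,\qquad\Phi_t(0):=0 .
\]
The space $(\T,\di)$ is proper. By Teichm\"uller's theorems, any two points $X,Y$ are joined by a unique geodesic. It has the form $t\mapsto p(\Phi_tq)$ for a unique $q\in Q(X)$, and $\norm q=\di(X,Y)$.

\begin{theorem}[Earle \cite{Earle}, Rees \cite{Rees02}]\label{thm:cost}
The function $c:=\frac12\di^2$ is $C^1$ on $\T\times\T$ and $C^2$ off the diagonal. With the notation above, $d_Xc(\cdot,Y)=-q$ and $d_Yc(X,\cdot)=\Phi_1(q)$.
\end{theorem}

\subsection{Period coordinates}

The orders of the zeros divide the non-zero differentials into finitely many \emph{strata}, which are locally closed complex submanifolds of $\Q$. Let $q\in Q(X)$ belong to a stratum $\Sigma$. Let $\hat X\to X$ be the double cover on which $q=\omega^2$ for an abelian differential $\omega$; it is disconnected if $q$ is a square. Let $Z\subset\hat X$ be the preimage of the zeros of even order. Denoting anti-invariant parts by a minus sign, we set
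\[
H:=H^1(\hat X;\R)^-,\qquad H_{\rm rel}:=H^1(\hat X,Z;\R)^-,\qquad R:=\ker(H_{\rm rel}\to H),
\]
and $2k:=\dim H$, $r:=\dim R$. We identify $R$ with the Euclidean space of anti-invariant functions on $Z$ having zero sum on each component of $\hat X$.

The class $[\omega]=\alpha+i\beta\in H_{\rm rel}\otimes\C$ gives local holomorphic coordinates on $\Sigma$ \cite{Veech}. Transporting cohomology along the orbit, we have $\g_s(\alpha+i\beta)=e^s\alpha+ie^{-s}\beta$. We normalize the intersection form on $H$ as
\[
I(a,b):=\frac1{2\norm q}\int_{\hat X}a\wedge b,\qquad\text{so that } I(\alpha,\beta)=1 .
\]

A vector $\delta=\delta\alpha+i\,\delta\beta\in T_q\Sigma$ is represented by a closed anti-invariant form vanishing near the zeros of $\omega$. The structure $\omega+\varepsilon\delta$ has Beltrami coefficient $\varepsilon\delta^{0,1}/\omega+O(\varepsilon^2)$, hence (cf.\ \cite{DH})
\begin{equation}\label{eq:dp}
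\langle\psi,dp(\delta)\rangle=\frac i4\int_{\hat X}\frac\psi\omega\wedge\delta,\qquad\forall\,\psi\in Q(X).
\end{equation}
Taking $\psi=q$, we see that the Liouville form restricts to $-\frac14\Im\int\omega\wedge\delta$ on $\Sigma$. Thus the canonical symplectic form restricts to a non-zero multiple of
\begin{equation}\label{eq:Omega}
\Omega(\delta,\delta'):=I(\delta\alpha,\delta'\beta)-I(\delta'\alpha,\delta\beta).
\end{equation}

For $|z|<1$, let $q_z$ be obtained by applying $w\mapsto w+z\bar w$ to the natural coordinates of $q$. Its periods are $[\omega]+z[\bar\omega]$, so $z\mapsto q_z$ is holomorphic. The curve $z\mapsto p(q_z)$ is the \emph{Teichm\"uller disc} of $q$, and
\begin{equation}\label{eq:disc}
q_{\tanh s}=(\cosh s)^{-2}\,\g_sq .
\end{equation}

\subsection{The K\"ahler--Einstein volume}

The measure $\m$ defines a Hermitian metric on $\det\Q$. If $\psi_1,\dots,\psi_d$ is a basis of $Q(X)$ and $\Psi:=\psi_1\wedge\dots\wedge\psi_d$, then $|\Psi|$ is determined by
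\begin{equation}\label{eq:m}
\m(V_1,\dots,V_n)=|\Psi|^{-2}\,\big|\det\big(\Re\langle\psi_j,V_l\rangle,\Im\langle\psi_j,V_l\rangle\big)\big| .
\end{equation}
Over the Deligne--Mumford compactification $\overline{\mathcal M}_g$, the bundle $\Q$ extends as the bundle of sections of the square of the dualizing sheaf. This extension is the logarithmic cotangent bundle, see \cite{HK}. We use two properties of $\m$.

\begin{itemize}
\item[(K1)] Every point of $\overline{\mathcal M}_g$ has an orbifold chart, with boundary $\{y_1\cdots y_e=0\}$ and $|y_i|<\frac12$, on which there is a holomorphic frame $\psi_1,\dots,\psi_d$ of the extended bundle such that $|\Psi|^2$ is comparable to $\prod_i(\log|y_i|)^2$.
\item[(K2)] There is $r_0>0$ such that, along every Teichm\"uller disc and for every holomorphic frame, the Laplacian of $\log|\Psi|^2$ is bounded in $C^1(\{|z|<r_0\})$ by a constant depending only on $g$.
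\end{itemize}

Property (K1) holds because the K\"ahler--Einstein metric is equivalent to a metric of Poincar\'e type, and also to the Teichm\"uller metric \cite{LSY}. In (K2), the Laplacian is a constant multiple of the density of the pulled-back K\"ahler--Einstein metric. This metric has bounded geometry: every point is the centre of a holomorphic chart of fixed size, in which it is uniformly equivalent to the Euclidean metric and has uniformly bounded derivatives \cite{Yeung}. Hence (K2) follows from Cauchy's estimates.

\section{The geometry of the linearized geodesic flow}\label{sec:linear}

\subsection{Lagrangian subspaces tangent to a stratum}

Fix $q\in\Sigma$ as above. Let $Q_0\subset Q(X)$ consist of the $\psi$ for which $\psi/\omega$ is holomorphic. Let $Q_1\supset Q_0$ consist of those for which $\psi/\omega$ has at most simple poles, all lying in $Z$. Division by $\omega$ identifies $Q_0$ with the anti-invariant abelian differentials, so $\dim Q_0=k$. Since there exist differentials of the third kind with prescribed residues, the residue map is an isomorphism $Q_1/Q_0\to R\otimes\C$. Therefore $\dim Q_1=k+r$.

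\begin{lemma}\label{lem:lagr}
Let $L$ be a Lagrangian subspace of $T_q\Q$ contained in $T_q\Sigma$. Then all zeros of $q$ have order at most two, $R\otimes\C\subset L$, and the image of $L$ in $H\otimes\C$ is Lagrangian for $\Omega$.
\end{lemma}

\begin{proof}
By \eqref{eq:Omega}, the image of $L$ in $H\otimes\C$ is isotropic, so its real dimension is at most $2k$. Thus
\[
2d=\dim L\leq2r+2k=2\dim Q_1\leq2d ,
\]
and equality holds throughout. This proves the last two claims and shows that $Q_1=Q(X)$. Suppose that $q$ has a zero of order at least three, and choose $\psi\in Q(X)$ not vanishing there. Then $\psi/\omega$ has a pole of order at least two, which is a contradiction.
\end{proof}

\begin{definition}[Hodge determinant]\label{def:W}
Let the zeros of $q$ have order at most two. Choose a basis $\psi_1,\dots,\psi_d$ of $Q(X)$ whose first $k$ elements span $Q_0$. We set
\[
W(q):=|\Psi|^{-2}\,\det\bigg(\int_X\frac{\psi_j\bar\psi_l}{|q|}\bigg)_{j,l\leq k}\det\bigg(\sum_{z\in Z}\Res_z\frac{\psi_j}{\omega}\ \overline{\Res_z\frac{\psi_l}\omega}\bigg)_{j,l>k}.
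\]
\end{definition}

The function $W$ does not depend on the basis. It is positive and smooth on each stratum where it is defined, and it is invariant under the mapping class group. If $q$ is principal, then $k=d$, the last factor is absent, and $W(\zeta q)=|\zeta|^{-d}W(q)$ for $\zeta\in\C^*$.

\subsection{The Jacobian determinant}

Let $*_s$ be the Hodge operator of $\g_sq$ on $H$. The classes of holomorphic forms are those of type $a+i*_sa$, so that
\[
*_s\alpha=e^{-2s}\beta,\qquad *_s\beta=-e^{2s}\alpha .
\]
Let $H_0$ be the $I$-orthogonal complement of $\alpha$ and $\beta$ in $H$, which is invariant under $*_s$. We define a symmetric bilinear form on $H_0$, and one on $\R^2\oplus H_0$, by
\[
S_0(s)(a,a'):=e^{2s}I(a,*_sa'),\qquad S(s):=\diag\big(s,\ e^{4s},\ S_0(s)\big).
\]
Write the image in $H\otimes\C$ of a tangent vector $\delta$ as
\[
\delta\alpha=x_1\alpha+x_2\beta+a,\qquad\delta\beta=x_3\alpha+x_4\beta+b,\qquad a,b\in H_0,
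\]
and introduce the coordinates
\[
\va:=(x_1+x_4,\ -x_2,\ a),\qquad\vp:=\big(\tfrac12(x_4-x_1),\ x_3,\ I(\cdot,b)\big).
\]
We regard them as vectors of $\R^{2k}$, using a basis of $H_0$ and its dual. Substituting in \eqref{eq:Omega} gives $\Omega(\delta,\delta')=\va\cdot\vp'-\va'\cdot\vp$.

\begin{prop}\label{prop:jac}
Let $L$ be as in Lemma \ref{lem:lagr}, with a basis $\delta_1,\dots,\delta_n$. There are a constant $C>0$ and $2k\times2k$ matrices $\mathbf A,\mathbf P$, with $\mathbf A^T\mathbf P$ symmetric, such that for all $t$ and $s:=t\norm q$,
\begin{equation}\label{eq:jac}
\m\big(d(p\circ\Phi_t)\delta_1,\dots,d(p\circ\Phi_t)\delta_n\big)=C\,W(\g_sq)\,e^{-2ks}\,\big|\det\big(\mathbf P-S(s)\mathbf A\big)\big| .
\end{equation}
\end{prop}

\begin{proof}
A change of basis only affects $C$. We may thus assume that $2r$ of the vectors span $R\otimes\C$. Let $\mathbf A$ and $\mathbf P$ have as columns the coordinates $\va$ and $\vp$ of the remaining $2k$ vectors. Then $\mathbf A^T\mathbf P$ is symmetric, by Lemma \ref{lem:lagr}.

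The relative variation of $\norm q$ along $\delta$ is $x_1+x_4$. Hence, setting $\dot s:=s(x_1+x_4)$,
\[
d\Phi_t(\delta)=e^s(\delta\alpha+\dot s\,\alpha)+ie^{-s}(\delta\beta-\dot s\,\beta).
\]
Modulo holomorphic classes, the image of this vector in $H\otimes\C$ is $i\xi$, where
\begin{equation}\label{eq:xi}
\begin{split}
\xi&=e^{-s}(\delta\beta-\dot s\beta)-e^s*_s(\delta\alpha+\dot s\alpha)\\
&=e^{-s}\Big[\big(x_4-x_1-2s(x_1+x_4)\big)\beta+\big(x_3+e^{4s}x_2\big)\alpha+\big(b-e^{2s}*_sa\big)\Big].
\end{split}
\end{equation}
Up to a fixed linear isomorphism, $\xi$ is the vector $e^{-s}(\vp-S(s)\va)$.

We now evaluate \eqref{eq:m} at $p(\g_sq)$, using \eqref{eq:dp} and a basis as in Definition \ref{def:W}. Let $\eta_j$ be the quotient of $\psi_j$ by the square root of $\g_sq$. By Stokes' theorem, the pairing of $\psi_j$ with $\delta\in R\otimes\C$ is a constant multiple of $\sum_{z\in Z}\delta(z)\Res_z\eta_j$. It vanishes for $j\leq k$, so the matrix in \eqref{eq:m} is block triangular.

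The flow acts on $R\otimes\C$ with real determinant one. Hence the block of $R\otimes\C$ contributes a constant times the last determinant in Definition \ref{def:W}.

For $j\leq k$, the form $\eta_j$ is holomorphic, and the pairing of $\psi_j$ with $d(p\circ\Phi_t)\delta$ equals $-\frac14\int\eta_j\wedge\xi$. Endow $H$ with the volume of the Hodge scalar product. Then the real determinant of $\xi\mapsto(\int\eta_j\wedge\xi)_{j\leq k}$ is a constant times the Gram determinant of $\eta_1,\dots,\eta_k$, that is, a constant times the first determinant in Definition \ref{def:W}. The Hodge volume is the symplectic volume of the intersection form, so it does not depend on $s$. Together with \eqref{eq:xi}, this gives \eqref{eq:jac}.
\end{proof}

\subsection{Variation of the Hodge norm}

\begin{lemma}\label{lem:S}
For every $s$, we have $S_0'>0$ and $-4S'\leq S''\leq4S'$. Moreover, the eigenvalues of
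\[
\mathcal S(S_0):=\tfrac12S_0'''(S_0')^{-1}-\tfrac34\big(S_0''(S_0')^{-1}\big)^2
\]
lie in $[-4,8]$.
\end{lemma}

\begin{proof}
Write $\omega=dx+i\,dy$ and $\lambda:=e^{4s}$. On real $L^2$ one-forms $\xi=\xi_xdx+\xi_ydy$ on $\hat X$, define
\[
(\xi,\zeta):=\frac1{2\norm q}\int\xi_y\zeta_y\,dx\,dy,\qquad\langle\xi,\zeta\rangle_\lambda:=\frac1{2\norm q}\int\xi_x\zeta_x\,dx\,dy+\lambda(\xi,\zeta).
\]
Up to a constant, $\langle\cdot,\cdot\rangle_\lambda$ is $e^{2s}$ times the $L^2$ product of $\g_sq$. Let $E$ be the closed subspace of exact forms. Then $S_0(a,a)=\langle a_\lambda,a_\lambda\rangle_\lambda$, where $a_\lambda$ is the representative of $a$ that is $\langle\cdot,\cdot\rangle_\lambda$-orthogonal to $E$.

Define $G\xi\in E$ by $\langle G\xi,e\rangle_\lambda=(\xi,e)$ for all $e\in E$. Then $(G\xi,\zeta)=\langle G\xi,G\zeta\rangle_\lambda$, so $G$ is symmetric for $(\cdot,\cdot)$. Moreover,
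\begin{equation}\label{eq:G}
0\leq\lambda^2(G\xi,G\xi)\leq\lambda(G\xi,\xi)\leq(\xi,\xi).
\end{equation}
Indeed, the middle inequality is $\lambda(G\xi,G\xi)\leq\langle G\xi,G\xi\rangle_\lambda$, and the last one follows from it by Cauchy--Schwarz. Differentiating the defining relations gives $\partial_\lambda a_\lambda=-Ga_\lambda$ and $\partial_\lambda G=-G^2$. Therefore, as quadratic forms in $a$,
\[
\partial_\lambda S_0=(a_\lambda,a_\lambda),\qquad\partial^2_\lambda S_0=-2(Ga_\lambda,a_\lambda),\qquad\partial_\lambda^3S_0=6(Ga_\lambda,Ga_\lambda).
\]

If $(a_\lambda,a_\lambda)=0$, then $a_\lambda=f\,dx$ is closed and co-closed, so $f$ is locally constant and $a\in\R\alpha\cap H_0=\{0\}$. Hence $S_0'=4\lambda\,\partial_\lambda S_0>0$.

Fix $s$ and choose a basis of $H_0$ in which $S_0'(s)=\mathrm{Id}$. Let $A$ and $B$ be the matrices of the forms $4\lambda^2(Ga_\lambda,a_\lambda)$ and $4\lambda^3(Ga_\lambda,Ga_\lambda)$. They are the compressions of $\lambda G$ and $(\lambda G)^2$ to the space of the $a_\lambda$. By \eqref{eq:G} and Bessel's inequality,
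\[
0\leq A^2\leq B\leq A\leq\mathrm{Id}.
\]
Since $\partial_s=4\lambda\partial_\lambda$, we obtain
\[
S_0''=4-8A,\qquad S_0'''=16-96A+96B,\qquad\mathcal S(S_0)=-4+48(B-A^2).
\]
The claims for $S_0$ follow, because $0\leq B-A^2\leq A-A^2\leq\frac14$. The inequality for the entries $s$ and $e^{4s}$ of $S$ is clear.
\end{proof}

\subsection{Proof of Theorem \ref{thm:flag}}\label{sec:flag}

Let $q$ be principal, with $\norm q=1$. Near $q$ the dual norm is smooth, being a quadratic function of the periods. Its Hessian along the fibre is $\int(\Im\,\psi\bar q/|q|)^2/|q|$, which is positive for $\psi\notin\R q$. Hence the Teichm\"uller metric is smooth and strongly convex near the velocities of the geodesic $p(\g_sq)$. In a parallel orthonormal frame, its normal Jacobi fields solve $Y''+\mathsf RY=0$, and the flag curvatures are the values of the symmetric matrix $\mathsf R$ on unit vectors.

Normal Jacobi fields correspond to the variations that annihilate both $d\norm\cdot$ and the Liouville form, that is, to $x_1=x_4=0$. We drop the first entry of $\va$ and $\vp$, and set $S_\perp:=\diag(e^{4s},S_0)$. The Wronskian of two Jacobi fields is a fixed non-zero multiple of $\Omega$. Write $Y(s)=U(s)\vp-V(s)\va$. By \eqref{eq:xi}, $Y(s)=0$ if and only if $\vp=S_\perp(s)\va$. Thus $U$ is invertible and $S_\perp=U^{-1}V$.

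The expression of $\Omega$ shows that $U^TU'$ is symmetric and that $U^TV'-(U')^TV=\varkappa\,\mathrm{Id}$ for a constant $\varkappa\neq0$. It follows that $S_\perp'=\varkappa(U^TU)^{-1}$. Differentiating, we find that $\Xi:=U^{-1}U'$ equals $-\frac12S_\perp''(S_\perp')^{-1}$. Consequently,
\[
U^{-1}\mathsf RU=-U^{-1}U''=-\Xi'-\Xi^2=\mathcal S(S_\perp)=\diag\big(-4,\mathcal S(S_0)\big).
\]
The conclusion follows from Lemma \ref{lem:S}.\qed

\section{The Hodge determinant along geodesics}\label{sec:W}

The goal of this section is the following estimate.

\begin{theorem}\label{thm:W}
There is $C_g>0$ such that, for every $q$ whose zeros have order at most two, the function $w(s):=\log W(\g_sq)$ satisfies $|w'|\leq C_g$ and $|w''|\leq C_g$.
\end{theorem}

For principal differentials, we show that near the boundary of the stratum $W$ is, up to harmless factors, a monomial in the flat sizes of the pieces of the degenerating surface. The case of double zeros then follows by approximation.

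\subsection{Multi-scale differentials}

Let $\mathcal P$ be the moduli space of principal quadratic differentials of genus $g$, with labelled zeros, modulo multiplication by $\C^*$. We use the following description of its compactification, constructed in \cite{BCGGM} for abelian differentials and in \cite{CMZ} for $k$-differentials.

\begin{theorem}[\cite{BCGGM,CMZ}]\label{thm:ms}
There is a compact complex orbifold $\overline{\mathcal P}\supset\mathcal P$ with the following properties.
\begin{itemize}
\item[(i)] Every $b\in\overline{\mathcal P}$ is the centre of an orbifold chart $U$, a polydisc with coordinates including $t_1,\dots,t_L,x_1,\dots,x_h$, in which $\mathcal P$ is the complement of $\{\prod t_i\prod x_j=0\}$. Over $U$ there are holomorphic families of stable pointed curves $X_u$ and of admissible double covers $\hat X_u$, and an anti-invariant section $\omega_u$ of the dualizing sheaf of $\hat X_u$. For $u\in\mathcal P$, the differential $\omega_u^2$ represents $u$.
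\item[(ii)] The components of $X_b$ are divided into non-empty levels $0,\dots,L$. There are positive integers $\ell_j$ such that $\omega_u/\prod_{j\leq i}t_j^{\ell_j}$ is holomorphic and nowhere vanishing near every point of level $i$ which is neither a node nor a marked point.
\item[(iii)] If $\prod t_i\neq0$, then $\omega_u^2$ is a section of the square of the dualizing sheaf of $X_u$, with simple zeros at the marked points and no other zeros.
\item[(iv)] The point $b$ is determined, up to finitely many choices, by the pointed curve $X_b$, its levels, and the limit differentials in (ii) up to one scalar for each level.
\end{itemize}
\end{theorem}

If $q=\zeta\,\omega_u^2$ with $u\in U\cap\mathcal P$, the \emph{size of the level $i$} of $q$ is
\[
\varsigma_i(q):=|\zeta|\prod_{j\leq i}|t_j|^{2\ell_j}.
\]

\begin{lemma}\label{lem:sizes}
Let $q^\nu$ be principal differentials whose classes converge to $b\in\overline{\mathcal P}$. Let $z_\nu\to0$ and $\tilde q^\nu:=(q^\nu)_{z_\nu}$. Then the classes of $\tilde q^\nu$ also converge to $b$, and each ratio $\varsigma_i(\tilde q^\nu)/\varsigma_i(q^\nu)$ is bounded away from $0$ and $\infty$.
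\end{lemma}

\begin{proof}
It suffices to argue along subsequences, so assume that the classes of $\tilde q^\nu$ converge to some $\tilde b$. The affine maps $f_\nu$ from $q^\nu$ to $\tilde q^\nu$ preserve the labelled zeros, and their dilatations tend to $1$. By compactness of quasiconformal maps, a subsequence converges, locally uniformly away from nodes and marked points, to an isomorphism $f\colon X_b\to X_{\tilde b}$ of pointed stable curves.

Let $v$ be a component of $X_b$. By Theorem \ref{thm:ms}(ii), there are scalars $\zeta_\nu$, depending only on the level of $v$ and with modulus equal to its size, such that $q^\nu/\zeta_\nu$ converges on $v$ to a non-zero differential $\chi$. Choose $\tilde\zeta_\nu$ and $\tilde\chi$ in the same way on $f(v)$. Local primitives $F_\nu$ and $\tilde F_\nu$ of the square roots of $q^\nu$ and $\tilde q^\nu$ can be chosen so that
\[
\tilde F_\nu\circ f_\nu=F_\nu+z_\nu\overline{F_\nu}.
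\]
Dividing by $\zeta_\nu^{1/2}$ and passing to the limit, we find that $\tilde q^\nu/\zeta_\nu$ converges to $f_*\chi$ on an open subset of $f(v)$. Therefore $\tilde\zeta_\nu/\zeta_\nu$ has a finite non-zero limit, and $f_*\chi$ is this limit times $\tilde\chi$.

The levels are determined by the relative orders of magnitude of the sizes. Hence $f$ preserves the levels, and it preserves the limit differentials up to one scalar on each level. By Theorem \ref{thm:ms}(iv), $\tilde b$ belongs to a finite set $\mathcal F$ that depends only on $b$.

Suppose that $\tilde b\neq b$, and choose a neighbourhood $O$ of $b$ with $\overline O\cap\mathcal F=\{b\}$. For large $\nu$, the path $\vartheta\mapsto(q^\nu)_{\vartheta z_\nu}$, $\vartheta\in[0,1]$, meets $\partial O$ at some $\vartheta_\nu$. The previous argument, applied to $\vartheta_\nu z_\nu$, gives a point of $\partial O\cap\mathcal F$, which is a contradiction. Thus $\tilde b=b$, and the claim on the sizes follows from the convergence of $\tilde\zeta_\nu/\zeta_\nu$.
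\end{proof}

Shrink $U$ so that it is mapped into a chart as in (K1), with frame $\psi_1,\dots,\psi_d$. On $X_b$, choose $a$-cycles of the components and loops around nodes, so as to obtain a system of $a$-cycles on the nearby smooth fibres. We take them disjoint from the nodes and the marked points. Do the same on $\hat X_b$. After shrinking $U$ again, the $a$-periods identify the sections of the dualizing sheaf with $\C^g$ and $\C^{g+d}$ respectively, on every fibre over $U$, see \cite[Ch.\ III]{Fay}. Let $\mathsf T$ and $\hat{\mathsf T}$ be the period matrices of the smooth fibres. Their imaginary parts are single-valued.

\begin{lemma}\label{lem:monomial}
There are integers $e_1,\dots,e_L$ and a nowhere vanishing holomorphic function $h_0$ on $U$ such that, for $u\in U\cap\mathcal P$,
\[
W(\omega_u^2)=|h_0(u)|^2\,\prod_{i=1}^L|t_i|^{2e_i}\cdot\frac{\det\Im\hat{\mathsf T}(u)}{|\Psi(u)|^2\,\det\Im\mathsf T(u)} .
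\]
\end{lemma}

\begin{proof}
Let $\varphi_1,\dots,\varphi_g$ be the normalized differentials of $X_u$, pulled back to $\hat X_u$. Let $h(u)$ be the determinant of the $a$-periods on $\hat X_u$ of
\begin{equation}\label{eq:basis}
\varphi_1,\dots,\varphi_g,\ \psi_1/\omega_u,\dots,\psi_d/\omega_u .
\end{equation}
For $u\in\mathcal P$, the Gram determinant of \eqref{eq:basis} is $|h|^2\det\Im\hat{\mathsf T}$. Invariant and anti-invariant forms are orthogonal, so it also equals $2^{g+d}\det\Im\mathsf T\cdot|\Psi|^2\,W(\omega_u^2)$. It remains to show that $h$ is a unit times a monomial in $t_1,\dots,t_L$.

Suppose that $\prod t_i\neq0$, possibly with some $x_j=0$. By Theorem \ref{thm:ms}(iii), the degree of the square of the dualizing sheaf on each component of $X_u$ is the number of its marked points. Thus $X_u$ is stable also as an unpointed curve. The cover $\hat X_u$ is unramified over the nodes, since $\omega_u$ is anti-invariant and has simple poles there. Hence \eqref{eq:basis} is a basis of the sections of the dualizing sheaf of $\hat X_u$. This shows that $h$ is holomorphic and nowhere vanishing on $\{\prod t_i\neq0\}$.

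On the $a$-cycles, the forms $\varphi_j$ and $\psi_j$ are bounded, while $|\omega_u|$ is bounded below by a constant times $\prod|t_j|^{\ell_j}$, by Theorem \ref{thm:ms}(ii). So $h$ has polynomial growth, and it is meromorphic on $U$. Its divisor is contained in $\{\prod t_i=0\}$, which concludes the proof.
\end{proof}

\begin{remark}
It is essential that the coordinates $x_j$ do not appear in the monomial. The quantity $-\log|x_j|$ is the modulus of a flat cylinder, up to normalization, and its derivative along a geodesic is unbounded.
\end{remark}

\subsection{Proof of Theorem \ref{thm:W} for simple zeros}

By \eqref{eq:disc} and the homogeneity of $W$, it is enough to bound the first two derivatives of $z\mapsto\log W(q_z)$ at $z=0$, uniformly in $q$. Suppose that they are unbounded along a sequence $q^\nu$. We may assume that the classes of $q^\nu$ converge to some $b\in\overline{\mathcal P}$.

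Let $U$ be the chart above, and let $U'\Subset U$ be a smaller polydisc with the same centre. There are $\varrho\in(0,r_0)$ and $C>1$ such that, for all large $\nu$ and all $|z|<\varrho$,
\begin{equation}\label{eq:stay}
(q^\nu)_z=\zeta(z)\,\omega^2_{u(z)}\ \text{ with }u(z)\in U',\qquad C^{-1}\leq\frac{\varsigma_i((q^\nu)_z)}{\varsigma_i(q^\nu)}\leq C\quad(0\leq i\leq L).
\end{equation}
Otherwise we would find $z_\nu\to0$, along a subsequence, contradicting Lemma \ref{lem:sizes}. The maps $\zeta$ and $u$ are holomorphic. By Lemma \ref{lem:monomial},
\[
\log W((q^\nu)_z)=-d\log|\zeta|+\sum_i2e_i\log|t_i|+\log|h_0|^2+\log\det\Im\hat{\mathsf T}-\log\det\Im\mathsf T-\log|\Psi|^2 .
\]
We claim that each term has bounded first and second derivatives at $z=0$, which gives a contradiction.

The functions $\log|\zeta|$, $\log|t_i|$ and $\log|h_0|$ are harmonic in $z$. Their oscillation on $\{|z|<\varrho\}$ is bounded by \eqref{eq:stay}, so their derivatives at $0$ are bounded.

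The map $\mathsf T$ sends the disc holomorphically into the Siegel half-space. A transformation $\mathsf T\mapsto M^T(\mathsf T-\Re\mathsf T(0))M$, with $M$ real, changes $\log\det\Im\mathsf T$ by a constant and achieves $\mathsf T(0)=i\,\mathrm{Id}$. The maps normalized in this way form a compact family, which bounds the derivatives of $\log\det\Im\mathsf T$. The same applies to $\hat{\mathsf T}$.

Finally, the functions $-\log|y_i|$ in (K1) are positive and harmonic in $z$. By Harnack's inequality and (K1), $\log|\Psi|^2$ has bounded oscillation on $\{|z|<\varrho/2\}$. Its Laplacian is bounded in $C^1$ by (K2), and the interior Schauder estimate proves the claim.\qed

\subsection{Proof of Theorem \ref{thm:W} for double zeros}

Let $q\in Q(X)$ have zeros of order at most two. Choose $\psi_*\in Q(X)$ not vanishing at the double zeros. For small $\varepsilon>0$, the differential $q^\varepsilon:=q+\varepsilon\psi_*$ is principal. We claim that, for every fixed $s$,
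\begin{equation}\label{eq:limit}
\lim_{\varepsilon\to0}\frac{W(\g_sq^\varepsilon)}{(\log1/\varepsilon)^{r}}=\Big(\frac\pi2\Big)^rW(\g_sq).
\end{equation}
This suffices. Indeed, up to additive constants, the smooth function $\log W(\g_sq)$ is then a pointwise limit of functions whose first two derivatives are bounded by $C_g$.

We have $\g_sq^\varepsilon\to\g_sq$. Near each double zero of $\g_sq$, choose converging holomorphic coordinates, on a disc of fixed radius, in which
\[
\g_sq=z^2dz^2,\qquad\g_sq^\varepsilon=(z^2-\gamma)\,u_\varepsilon(z)\,dz^2,\qquad u_\varepsilon\to1\ \text{ uniformly}.
\]
The flat distance between the two zeros in the disc is comparable to $|\gamma|$. For $s=0$ it is comparable to $\varepsilon$, and the affine map is $e^{|s|}$-bi-Lipschitz. Hence $|\gamma|$ is comparable to $\varepsilon$, and $\int|z^2-\gamma|^{-1}dx\,dy=\pi\log(1/\varepsilon)+O(1)$ on the disc. Therefore, for converging differentials $\psi^\varepsilon\to\psi$ and $\tilde\psi^\varepsilon\to\tilde\psi$,
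\begin{equation}\label{eq:gram}
\int\frac{\psi^\varepsilon\,\overline{\tilde\psi^\varepsilon}}{|\g_sq^\varepsilon|}=\Big(\pi\sum\psi(0)\overline{\tilde\psi(0)}+o(1)\Big)\log\frac1\varepsilon ,
\end{equation}
where the sum runs over the double zeros. Each of them has two preimages in $Z$, at which $\psi/\sqrt{\g_sq}$ has residues $\pm\psi(0)$.

Let $Q_0^\varepsilon$ be the space of the $\psi^\varepsilon$ for which $\psi^\varepsilon/\sqrt{\g_sq^\varepsilon}$ has zero period along the boundary of every disc. These periods converge to $2\pi i$ times the residues, which define a linear map of rank $r$. The period map also has rank at most $r$. In fact, if $q$ is not a square, there are exactly $r$ discs. If $q$ is a square, there are $r+1$ discs, but the square root is single-valued outside them and the periods sum to zero. Hence $Q_0^\varepsilon$ has dimension $k$ and converges to $Q_0$.

Up to sign, the period along the boundary of a disc is $2\pi i\,\psi^\varepsilon(0)\,u_\varepsilon(0)^{-1/2}+O(\varepsilon)$. So a bounded family $\psi^\varepsilon\in Q^\varepsilon_0$ satisfies $|\psi^\varepsilon(z)|\leq C(|z|+\varepsilon)$ on the discs. For such a family, the integrand in \eqref{eq:gram} is uniformly integrable. Thus the integral converges to the corresponding one for $\g_sq$.

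Choose converging bases whose first $k$ elements span $Q_0^\varepsilon$. In the Gram matrix of $\g_sq^\varepsilon$, the upper $k\times k$ block converges to the first matrix of Definition \ref{def:W}, and the off-diagonal blocks are bounded. By \eqref{eq:gram}, the lower $r\times r$ block, divided by $\frac\pi2\log(1/\varepsilon)$, converges to the second matrix. This proves \eqref{eq:limit}.\qed

\section{Validity of the $\cd(K,N)$ condition}\label{sec:CD}

\subsection{Volume distortion along geodesics}

\begin{prop}\label{prop:ode}
For every $N>n$ there is $\kappa=\kappa(g,N)>0$ with the following property. Let $q$ and $L$ be as in Lemma \ref{lem:lagr}, and let $J(t)$ be the left-hand side of \eqref{eq:jac}. On every interval where $J>0$, and for every $N'\geq N$,
\[
\big(J^{1/N'}\big)''\leq\frac{\kappa\norm q^2}{N'}\,J^{1/N'} .
\]
\end{prop}

\begin{proof}
We differentiate with respect to $s=t\norm q$. Set
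\[
M:=\mathbf P-S\mathbf A,\qquad\ell:=\log|\det M|,\qquad\Theta:=\mathbf AM^{-1}.
\]
The matrix $\Theta$ is symmetric, because $M^T\mathbf A$ is. Moreover $\Theta'=\Theta S'\Theta$ and $\ell'=-\tr(\Theta S')$. By Lemma \ref{lem:S}, we can write $S''=(S')^{1/2}D\,(S')^{1/2}$, with $D$ symmetric and of operator norm at most $4$. Setting $Y:=(S')^{1/2}\Theta\,(S')^{1/2}$, we obtain
\[
\ell'=-\tr Y,\qquad\ell''=-\tr(YD)-\tr(Y^2).
\]
These matrices have size $2k\leq n$. Hence, for $\varepsilon\in(0,1)$,
\[
\ell''\leq-(1-\varepsilon)\tr(Y^2)+\frac{4n}\varepsilon\leq-\frac{1-\varepsilon}n(\ell')^2+\frac{4n}\varepsilon .
\]
Let $j:=\log J$. By Proposition \ref{prop:jac} and Theorem \ref{thm:W},
\[
j''\leq\ell''+C_g,\qquad(j')^2\leq(1+\varepsilon)(\ell')^2+(1+\varepsilon^{-1})(C_g+n)^2 .
\]
Choose $\varepsilon$ with $(1+\varepsilon)/N\leq(1-\varepsilon)/n$. Then $j''+(j')^2/N'\leq\kappa$ for all $N'\geq N$, with $\kappa$ depending only on $g$ and $N$. This is the claim.
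\end{proof}

\subsection{Regularity of optimal transport}

The flow $\Phi_t$ is not smooth across strata, but it is smooth on each of them. This is enough to differentiate optimal maps almost everywhere.

\begin{prop}\label{prop:OT}
Let $\mu_0,\mu_1\ll\m$ be probability measures with finite second moment, and let $\pi$ be an optimal plan for the cost $c$. There are a Borel map $x\mapsto q(x)\in Q(x)$ and disjoint Borel sets $E_0,E_1,\dots$, whose union has full $\mu_0$-measure, such that the maps $T_t(x):=p(\Phi_tq(x))$ have the following properties.
\begin{itemize}
\item[(i)] The plan $\pi$ is induced by $T_1$, and $T_t$ is injective on $\bigcup E_i$ for every $t\in[0,1]$.
\item[(ii)] On $E_0$, we have $q=0$. For $i\geq1$, the map $q|_{E_i}$ is Lipschitz and takes values in a compact subset of a stratum $\Sigma_i$. Every $x\in E_i$ is a density point of $E_i$ and a differentiability point of $q|_{E_i}$. The image $L_x$ of the differential is Lagrangian and contained in $T_{q(x)}\Sigma_i$.
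\item[(iii)] For $x\in E_i$, the Jacobian $J_t(x)$ of $T_t|_{E_i}$ with respect to $\m$ is positive for all $t\in[0,1)$.
\end{itemize}
\end{prop}

\begin{proof}
By Kantorovich duality \cite[Thm.\ 5.10]{Villani}, there are functions $\phi_0,\phi_1$ with $\phi_1(y)-\phi_0(x)\leq c(x,y)$, such that $\pi$ is concentrated on the Borel set $\Gamma$ where both are finite and equality holds.

Cover the complement of the diagonal by countably many products $B\times B'$ of disjoint closed coordinate balls. For each of them, let $\Gamma_*:=\Gamma\cap(B\times B')$, let $F$ and $F'$ be the two projections of $\Gamma_*$, and set
\[
\phi(x):=\sup_{y\in F'}\big(\phi_1(y)-c(x,y)\big).
\]
By Theorem \ref{thm:cost}, $\phi$ is semiconvex on $B$, and it coincides with $\phi_0$ on $F$. Let $x$ be a density point of $F$ at which $\phi$ is differentiable. For every $y$ with $(x,y)\in\Gamma$, the function $\phi_0+c(\cdot,y)$ has a minimum at $x$. Hence $d_x\phi=-d_xc(\cdot,y)$, and $y=p(\Phi_1(d_x\phi))$ is uniquely determined. We set $q(x):=d_x\phi$. If $x$ lies in none of the sets $F$, then $(x,y)\in\Gamma$ forces $y=x$, and we set $q(x):=0$. Thus $\pi$ is induced by $T_1$. Exchanging $\mu_0$ and $\mu_1$, we see that $T_1$ is injective outside a $\mu_0$-null set.

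The gradient of a semiconvex function is Lipschitz on each set of a countable family covering almost all of its domain. Its differential is symmetric almost everywhere, by Alexandrov's theorem. Splitting these sets according to the stratum of $q(x)$, and removing a null set, we obtain (ii).

Fix $t\in(0,1)$, and define
\[
f_x(w):=\phi_0(x)+\frac{c(x,w)}t,\qquad h_x(w):=\phi_1(T_1x)-\frac{c(w,T_1x)}{1-t}.
\]
The triangle inequality gives $h_{x'}\leq f_x$ for all $x,x'\in\bigcup E_i$. At $z:=T_t(x)$, the functions $f_x$ and $h_x$ have the same value and the same differential $\xi:=\Phi_tq(x)$.

If also $T_t(x')=z$, then $h_x\leq f_{x'}$ and $h_{x'}\leq f_x$ force all four functions to agree at $z$. Their differentials agree as well, so $\Phi_tq(x)=\Phi_tq(x')$ and $x=x'$. This completes the proof of (i).

For (iii), we use Mather's shortening argument, cf.\ \cite[Ch.\ 8]{Villani}. Let $x\in E_i$ with $i\geq1$, and let $x'\in E_i$ be close to $x$. Put $z':=T_t(x')$ and $\xi':=\Phi_tq(x')$. Since $z$ differs from $x$ and $T_1x$, the four functions are uniformly $C^2$ in a chart around $z$. Adding the inequalities $h_{x'}(w)\leq f_x(w)$ and $h_x(z)\leq f_{x'}(z)$, and using Taylor's formula, we get
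\[
(\xi'-\xi)\cdot(w-z)\leq C\big(|w-z|^2+|w-z'|^2+|z-z'|^2\big).
\]
Choosing $w-z$ of length $|z-z'|$ and parallel to $\xi'-\xi$ yields $|\xi'-\xi|\leq6C|z'-z|$. Since $x$ is a density point of $E_i$, every $\delta\in L_x$ with $dp(d\Phi_t\delta)=0$ satisfies $d\Phi_t\delta=0$. As $\Phi_t$ is a diffeomorphism of $\Sigma_i$, this gives $\delta=0$. Hence $J_t(x)>0$. The cases $t=0$ and $i=0$ are trivial.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Fix $N>n$ and let $\kappa$ be given by Proposition \ref{prop:ode}. Let $\mu_0=\rho_0\m$ and $\mu_1=\rho_1\m$ have finite second moment. With the notation of Proposition \ref{prop:OT}, the measures $\mu_t:=(T_t)_\#\mu_0$ form a Wasserstein geodesic.

Each $T_t$ is injective, and Lipschitz on every $E_i$. For $t<1$ its Jacobian is positive, so $\mu_t=\rho_t\m$ for some density $\rho_t$. For $t=1$, the Jacobian is positive $\mu_0$-almost everywhere, because $\mu_1\ll\m$. By the area formula, for every $t\in[0,1]$,
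\begin{equation}\label{eq:MA}
\rho_0(x)=\rho_t(T_tx)\,J_t(x)\qquad\text{for $\mu_0$-a.e. }x .
\end{equation}

Let $x\in E_i$ with $i\geq1$, and set $\theta:=\norm{q(x)}=\di(x,T_1x)$. Up to a constant, $J_t(x)$ is the left-hand side of \eqref{eq:jac} for the subspace $L_x$. It is continuous on $[0,1]$, positive on $[0,1)$ and equal to $1$ at $t=0$. Proposition \ref{prop:ode} and the maximum principle give, for $N'\geq N$,
\[
J_t(x)^{1/N'}\geq\sigma^{(1-t)}_{-\kappa,N'}(\theta)+\sigma^{(t)}_{-\kappa,N'}(\theta)\,J_1(x)^{1/N'} .
\]
On $E_0$ the same inequality holds, with $\theta=0$ and $J_t\equiv1$. By Remark \ref{rmk:coeff}, we can replace $\sigma_{-\kappa,N'}$ with $\tau_{-2\kappa,N'}$. Multiplying by $\rho_0(x)^{-1/N'}$ and using \eqref{eq:MA}, we obtain
\[
\rho_t(T_tx)^{-1/N'}\geq\tau^{(1-t)}_{-2\kappa,N'}(\theta)\,\rho_0(x)^{-1/N'}+\tau^{(t)}_{-2\kappa,N'}(\theta)\,\rho_1(T_1x)^{-1/N'}
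\]
for $\mu_0$-almost every $x$. Integrating with respect to $\mu_0$ gives \eqref{eq:CD}, with $K=-2\kappa$.\qed

\begin{remark}
The measure enters the proof only through (K1) and (K2), and the exponent $2$ in (K1) plays no role. Hence Theorem \ref{thm:main} holds for every smooth invariant volume form that satisfies (K2), and satisfies (K1) with any real exponent in place of $2$.
\end{remark}

\end{document}
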